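\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage[noadjust]{cite}

\calclayout

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Sp}{\mathbb{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title[Banach spaces containing the slit carpet]{The Banach spaces that contain the slit carpet, and the sharp distortion of its finite stages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
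We show that Merenkov's slit carpet embeds bi-Lipschitzly into a Banach space if and only if that space contains a bounded infinite $\delta$-tree. Such a space contains every doubling metric space of Lipschitz dimension one. The $n$th stage of the carpet has $L^p$ distortion comparable to $(n/\log n)^{1/\max\{2,p\}}$ for $p\in(1,\infty)$, which settles a problem of Eriksson-Bique and Joutsenlahti. We also give an Ahlfors regular space that has a regular map to $\R^3$ but no bi-Lipschitz embedding into $L^1$.
\end{abstract}

\maketitle

\section{Introduction}

Heinonen and Semmes asked in 1997 whether an Ahlfors regular metric space with a regular map into a Euclidean space must have a bi-Lipschitz embedding into a Euclidean space \cite[Question 8]{HS}. David and Eriksson-Bique \cite{DEB} showed that it need not. Their example is the slit carpet $\M$ of Merenkov \cite{Me}. To build it, one cuts every dyadic subsquare of $[0,1]^2$ along a central vertical segment of half its height, and measures distance by paths that do not cross the cuts. Making only the first $n$ generations of cuts gives a space $\M_n$. Section \ref{sec:notation} contains the precise definitions.

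The main theorem of \cite{DEB} is that no uniformly convex Banach space contains a bi-Lipschitz copy of $\M$. Recently, Eriksson-Bique and Joutsenlahti \cite{EBJ} extended this to all spaces with the Radon--Nikod\'ym property (RNP). They also showed that $\M$ has Lipschitz dimension one, so that it does embed into $L^1$ by a theorem of Cheeger and Kleiner \cite{CK}. These results raise the following question.

\begin{question}\label{q:main}
\textit{Exactly which Banach spaces contain a bi-Lipschitz copy of $\M$?}
\end{question}

We give a complete answer. A Banach space has the \textit{infinite tree property} if, for some $\delta>0$, it has a non-empty bounded subset $H$ in which every point $h$ is the midpoint of two points $h\pm w\in H$ with $\|w\|\geq\delta$.

\begin{theorem}\label{thm:main}
For a Banach space $B$, the following are equivalent.
\begin{enumerate}
\item The slit carpet $\M$ admits a bi-Lipschitz embedding into $B$.
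\item $B$ has the infinite tree property.
\item Every doubling metric space of Lipschitz dimension at most one admits a bi-Lipschitz embedding into $B$.
\end{enumerate}
\end{theorem}

The infinite tree property holds in $L^1$ and fails in every space with the RNP, so Theorem \ref{thm:main} contains the results on $\M$ quoted above. It also shows that the RNP is not the dividing line. Bourgain and Rosenthal \cite{BR} constructed a subspace of $L^1$ that has neither the RNP nor the infinite tree property, and $\M$ does not embed into it. On the other hand, by a theorem of Stegall \cite{St}, $\M$ embeds into every \textit{dual} space without the RNP. For doubling spaces, (3) extends the Cheeger--Kleiner theorem from $L^1$ to the largest possible class of targets.

Our second result is quantitative. Write $c_B(X)$ for the least distortion of an embedding of $X$ into $B$. It was shown in \cite[Theorem 1.1]{EBJ} that the Euclidean distortion of $\M_n$ lies between constant multiples of $\sqrt{n/\log n}$ and $\sqrt n$, and it was left open whether the logarithm is necessary. It is.

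\begin{theorem}\label{thm:quant}
For $n\geq 2$ and $p\in(1,\infty)$,
$$ c_{\R^3}(\M_n)\approx \sqrt{\frac{n}{\log n}} \qquad\text{and}\qquad c_{L^p}(\M_n)\approx \left(\frac{n}{\log n}\right)^{1/\max\{2,p\}}, $$
with constants depending at most on $p$. Moreover, $\sup_n c_B(\M_n)<\infty$ if and only if $B$ is not superreflexive.
\end{theorem}

Here $\R^3$ cannot be replaced by $\R^2$; see Remark \ref{rem:plane}.

Since $\M$ embeds into $L^1$, one might hope that the Heinonen--Semmes question has a positive answer with $L^1$ as the target. The three-dimensional slit space $\Sp$, made by cutting the unit cube along squares, shows that it does not. Slit spaces of this kind were studied by Hakobyan \cite{Hak}.

\begin{theorem}\label{thm:sponge}
The space $\Sp$ is Ahlfors $3$-regular, has a regular map into $\R^3$, and has Lipschitz dimension two. It admits no bi-Lipschitz embedding into any space $L^1(\mu)$, nor into any Banach space without the infinite tree property.
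\end{theorem}

In particular, ``one'' cannot be replaced by ``two'' in Theorem \ref{thm:main}(3) or in the Cheeger--Kleiner theorem.

The idea of passing between trees and embeddings through difference quotients comes from work of Johnson and Schechtman \cite{JS} and Ostrovskii \cite{Os11,Os14} on diamond graphs. The main difficulty in Theorem \ref{thm:main} is that an arbitrary tree carries no basis-like structure, so contributions from different scales may cancel. We work with a cell decomposition like that of \cite{CK}, show that a bounded tree offers very many well-separated choices in each cell, and choose among them by the Lov\'asz local lemma. The local lemma was used for Assouad-type embeddings by Naor and Neiman \cite{NN}, among others.

In Theorem \ref{thm:quant}, the new part is the upper bound, which opens each slit along a very thin triangle. The lower bound adapts to $L^p$ the argument of \cite{DEB,EBJ}, which in turn builds on \cite{BK}. The proof of Theorem \ref{thm:sponge} uses the method of monotone cuts, due to Cheeger and Kleiner \cite{CKmon} and Lee and Raghavendra \cite{LR}.

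We end the introduction with a remark and a question.

\begin{remark}
Ostrovskii \cite{Os14} characterized the infinite tree property by maps of the infinite diamond that are bi-Lipschitz on a prescribed set of pairs; see also \cite{BLP}. Theorem \ref{thm:main} characterizes it by the bi-Lipschitz embeddability of a single compact space, which appears to be new. Ostrovskii asked whether the infinite diamond itself embeds into every space with this property. The diamond is not doubling, and we do not answer his question.
\end{remark}

\begin{question}
What is the order of growth of $c_B(\M_n)$ for an arbitrary superreflexive space $B$?
\end{question}

Lemma \ref{lem:lower} and Proposition \ref{prop:upper} give lower and upper bounds, but we do not know that they match in general.

\section{Notation and constructions}\label{sec:notation}

\subsection{Metric spaces and Banach spaces}
We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, and $a\approx b$ if also $b\lesssim a$. A metric space is \textit{doubling} if there are $C_0,\alpha$ such that, for all $r>0$ and $\lambda\geq1$, an $r$-separated subset of a ball of radius $\lambda r$ has at most $C_0\lambda^\alpha$ points. It is \textit{Ahlfors $D$-regular} if balls of radius $r$, up to the diameter, have $D$-dimensional Hausdorff measure $\approx r^D$. Ahlfors regular spaces are doubling.

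Banach spaces are real. A \textit{$\delta$-tree of depth $m\leq\infty$} is a family of vectors $(b_t)$, indexed by the finite words $t$ of length at most $m$ in the letters $+$ and $-$, such that
$$ b_{t\pm}=b_t\pm w_t \quad\text{with}\quad \|w_t\|\geq\delta $$
whenever $t$ has length less than $m$. Thus the infinite tree property says that there is a bounded $\delta$-tree of infinite depth.

By James \cite{Ja}, $B$ fails to be superreflexive exactly when, for some $\delta>0$, its unit ball contains $\delta$-trees of every finite depth. By Pisier \cite{Pi}, a superreflexive space has an equivalent norm such that, for some $q\geq2$ and $\kappa>0$,
\begin{equation}\label{eq:convex}
\tfrac12\left(\|a+b\|^q+\|a-b\|^q\right)\geq \|a\|^q+\kappa\|b\|^q \quad\text{for all } a,b.
\end{equation}
The norm of $L^p$, $p\in(1,\infty)$, satisfies \eqref{eq:convex} with $q=\max\{2,p\}$; see \cite{BCL}.

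\subsection{Bi-Lipschitz, regular, and Lipschitz light mappings}
A map $f$ into a Banach space has \textit{distortion at most $L$} if, after multiplying $f$ by a constant,
\begin{equation}\label{eq:bilip}
d(p,p')\leq \|f(p)-f(p')\|\leq L\,d(p,p') \quad\text{for all } p,p'.
\end{equation}
A Lipschitz map is \textit{regular} \cite{DS} if, for some $C$, the pre-image of each ball of radius $r$ is covered by $C$ balls of radius $Cr$.

An \textit{$r$-path} is a finite sequence of points with consecutive distances at most $r$. The \textit{$r$-components} of a set are the classes of points that can be joined by $r$-paths in the set. A Lipschitz map $u\colon Y\to\R^m$ is \textit{Lipschitz light} if there is $C\geq1$ such that, whenever $W\subseteq\R^m$ has diameter at most $r$, the $r$-components of $u^{-1}(W)$ have diameter at most $Cr$. The \textit{Lipschitz dimension} of $Y$ is the least $m$ for which such a map exists \cite{CK}.

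\subsection{Construction of the slit spaces}
Let $D\in\{2,3\}$, and write points of $Q_0=[0,1]^D$ as $(x,y)\in\R\times\R^{D-1}$. A dyadic cube in $Q_0$ has \textit{level} $k$ if its side length is $2^{-k}$. If its center is $(x_s,y_s)$, its \textit{slit} is
$$ s=\{(x_s,y):\delta_s(y)\geq0\}, \qquad\text{where}\quad \delta_s(y)=2^{-k-2}-|y-y_s|_\infty .$$
Slits of level $k$ lie in hyperplanes on which $x$ is an odd multiple of $2^{-k-1}$. Hence they all miss
$$A=\{(x,y)\in Q_0: x\text{ is not a dyadic rational}\}.$$
Let $d_n$ be the shortest path metric of $Q_0$ with the slits of level less than $n$ removed, and let $d_\infty=\sup_n d_n$ on $A$. For $D=2$, the completion of $(A,d_n)$ is $\M_n$, and $\M=\M_\infty$. These are the spaces of \cite{Me,DEB}. For $D=3$, the completion of $(A,d_\infty)$ is $\Sp$. In each case the inclusion of $A$ extends to a $1$-Lipschitz map $\pi$ onto $Q_0$.

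\begin{lemma}\label{lem:basic}
Let $n\leq\infty$ and $d=d_n$.
\begin{enumerate}
\item In $A$ we have $d((x,y),(x,y'))=|y-y'|$. If $Q$ is a dyadic cube of side $\ell$, then $A\cap Q$ has $d$-diameter at most $4\ell$.
\item For dyadic $x_0\in(0,1)$, the one-sided limits $(x_0^\pm,y)=\lim_{x\to x_0^\pm}(x,y)$ exist in the completion. Their distance is $2\delta_s(y)$ if $(x_0,y)$ lies in a slit $s$ of level less than $n$, and is zero otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (1) is clear. Note that a segment $(a,a+2^{-j})\times\{y_0\}$ with $a\in2^{-j}\Z$ and $y_0\in 2^{-j}\Z^{D-1}$ meets no slit. Two points of $A\cap Q$ can be joined by moving in the $y$ variable to such a segment on an edge of $Q$, and then along it. This proves (1), and hence the existence of the limits in (2).

If $(x_0,y)$ is in no removed slit, the same is true of $(x_0,y_0)$ for nearby dyadic $y_0$. Crossing there shows that the two limits agree. If $(x_0,y)\in s$, moving to just outside $s$ gives the upper bound $2\delta_s(y)$. The lower bound holds because a path between the two sides crosses $\{x=x_0\}$ outside $s$.
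\end{proof}

The closures of the sets $A\cap Q$, for $Q$ of level $k$, cover the completion. They have diameter at most $4\cdot2^{-k}$, and $\pi$ maps them onto the cubes $Q$. It follows that $\pi$ is regular and that $\M$ and $\Sp$ are Ahlfors $D$-regular. For $\M$, these facts are from \cite{Me} and the next lemma is from \cite{EBJ}.

\begin{lemma}\label{lem:light}
The Lipschitz dimension of $\M$ is at most $1$, and that of $\Sp$ is at most $2$.
\end{lemma}

\begin{proof}
Let $U(x,y)=(y_i-3^{-i}x)_{i=1}^{D-1}$ and $u=U\circ\pi$. Consider an $r$-path in $u^{-1}(W)$, where $W$ has diameter at most $r$, and fix $w\in W$. Move the points of the path by less than $r$ into $A$. For any finite $n$, they can then be joined by a curve $\gamma$ in $Q_0$ that avoids the slits of level less than $n$ and on which $|U-w|\leq C_1r$, with $C_1$ absolute. We may assume that $r$ is small. Choose $k$ with $12C_1r<2^{-k}\leq24C_1r$, and take $n>k$.

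Among any nine consecutive hyperplanes $x=(l+\frac12)2^{-k}$, one meets the line $\{U=w\}$ at a point with $2^ky_i\in\Z+[\frac13,\frac23]$ for all $i$. In that hyperplane, every point of $Q_0$ with $|U-w|\leq C_1r$ belongs to a slit of level $k$. So $\gamma$ does not cross it. Hence $x$, and therefore also $y$, varies by $\lesssim r$ along $\gamma$. As $\pi$ is regular, the $r$-path is covered by boundedly many balls of radius $\lesssim r$, and so has diameter $\lesssim r$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first extract a tree from an embedding, and then build an embedding from a tree. The first lemma converts bounded branching into dyadic branching.

\begin{lemma}\label{lem:mix}
Let $H\subseteq B$ be non-empty and bounded, and let $K\in\N$. Suppose that each point of $H$ is the average of $K$ points of $H$, with repetitions allowed, two of which are at distance at least $1$. Then $B$ has the infinite tree property.
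\end{lemma}

\begin{proof}
Let $k=K+5$ and $\gamma=1/(kK)$. Let $\widehat H$ be the set of convex combinations of at most $k$ points of $H$. Given $h\in\widehat H$, apply the hypothesis to a term of largest weight. This gives a convex combination
$$ h=\sum_{i=1}^m\mu_ih_i,\qquad h_i\in H,\quad m\leq 2k-6,\quad \mu_1,\mu_2\geq\gamma,\quad \|h_1-h_2\|\geq1. $$
Let $(\sigma_3,\dots,\sigma_m)$ be an extreme point of the polytope
$$\Big\{\sigma\in[-1,1]^{m-2}:\sum\sigma_i=\sum\sigma_i\mu_i=0\Big\}.$$
At most two of its coordinates differ from $\pm1$. Since the coordinates sum to zero, each of the values $1$ and $-1$ occurs at least $(m-6)/2$ times. Set
$$ w=\sum_{i\geq3}\sigma_i\mu_ih_i\pm\gamma(h_1-h_2), $$
with the sign chosen so that $\|w\|\geq\gamma$. Both $h+w$ and $h-w$ are convex combinations of at most $m/2+3\leq k$ of the $h_i$, so they lie in $\widehat H$.
\end{proof}

\begin{proposition}\label{prop:necessary}
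If $\M$ or $\Sp$ admits a bi-Lipschitz embedding into $B$, then $B$ has the infinite tree property.
\end{proposition}

\begin{proof}
Let $f$ satisfy \eqref{eq:bilip}. By Lemma \ref{lem:basic}(1), $f$ is continuous on $A$ for the Euclidean topology. Let $e$ be the unit vector in the $y_1$ direction, and call the face of a cube on which $y_1$ is least its \textit{bottom}. For a dyadic cube $Q$ of side $\ell$, let $h_Q$ be the mean of
$$ \ell^{-1}\big(f(p+\ell e)-f(p)\big) $$
over the points $p\in A$ in the bottom of $Q$. Then $\|h_Q\|\leq L$, and $h_Q$ is the average of $h_{Q'}$ over the children $Q'$ of $Q$.

Fix $N$ with $2^N\geq64L$. Let $c$ be the center of $Q$, and let $b=c-\frac\ell4e$, a point on the edge of its slit. By Lemma \ref{lem:basic}(2), $c$ has two one-sided limits $c^\pm$ at distance $\ell/2$, while those of $b$ agree. On each side of the slit, take a column of $2^{N-2}$ dyadic cubes of side $2^{-N}\ell$ having $[b,c]$ as an edge. The average of $h_{Q'}$ over a column is the mean of $\frac4\ell(f(p+\frac\ell4e)-f(p))$ over its bottom. By Lemma \ref{lem:basic}(1), it is within $32L2^{-N}\leq\frac12$ of
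$$\tfrac4\ell\big(f(c^\pm)-f(b)\big).$$
These two vectors are at distance at least $2$. Hence two cubes $Q',Q''\subseteq Q$ of side $2^{-N}\ell$ satisfy $\|h_{Q'}-h_{Q''}\|\geq1$. Now apply Lemma \ref{lem:mix} to $H=\{h_Q\}$ with $K=2^{DN}$.
\end{proof}

For the converse, fix a set $H$ in the unit ball of $B$ as in the definition of the infinite tree property, with constant $\delta$. The next lemma provides many ways to perturb a segment of slope $h\in H$ while keeping all slopes in $H$.

\begin{lemma}\label{lem:moves}
Given $\nu\in\N$, there is $c=c(\delta,\nu)>0$ with the following property. For every sufficiently large power $R$ of $4$, there are $K\geq cR^\nu$ and continuous maps $\psi_{h,1},\dots,\psi_{h,K}\colon[0,R]\to B$, for $h\in H$, such that
\begin{enumerate}
\item $\psi_{h,i}(0)=\psi_{h,i}(R)=0$, and on each interval $[j-1,j]$ with $j\in\{1,\dots,R\}$, the map $\psi_{h,i}$ is affine with derivative in $H-h$;
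\item $\|\psi_{h,i}(t)-\psi_{h,i'}(t)\|\geq100$ whenever $i\neq i'$ and $t\in[R/6,5R/6]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=\delta/(2\nu+2)$ and fix $m>4\nu^2/\delta^2$. Splitting repeatedly, $m$ times, writes $h$ as the average of a list of $2^m$ points of $H$.

We claim that this list does not lie within distance $\eta$ of a subspace $E$ of dimension at most $\nu$. If it did, so would every increment $w$ used in the splitting. An Auerbach basis of $E$ gives functionals $\lambda_1,\dots,\lambda_\nu$ on $B$ of norm at most $1$ with $\|e\|\leq\sum_i|\lambda_i(e)|$ for $e\in E$. Then
$$\sum_i|\lambda_i(w)|\geq\delta-(\nu+1)\eta=\delta/2.$$
So each round of splitting raises the average of $\sum_i\lambda_i^2$ over the list by at least $\delta^2/(4\nu)$. This average never exceeds $\nu$, contradicting the choice of $m$.

By the claim, the list contains $h_0,\dots,h_\nu$ with $\dist(h_i,\spn\{h_0,\dots,h_{i-1}\})\geq\eta$ for $1\leq i\leq\nu$. Estimating the coefficients one at a time, starting from the last, we get $\rho=\rho(\delta,\nu)>0$ such that
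\begin{equation}\label{eq:indep}
\Big\|\sum_{i=1}^\nu\tau_i(h_i-h_0)\Big\|\geq\rho\max_i|\tau_i| \quad\text{for all }\tau\in\R^\nu.
\end{equation}

Repeat each entry of the list $R/2^m$ times, obtaining $R$ vectors with average $h$. Let $a=\lfloor R/(6\nu2^m)\rfloor$. For $\tau\in\{0,\dots,a\}^\nu$, order the $R$ vectors as follows. First come $\tau_i$ copies of $h_i$ and $a-\tau_i$ copies of $h_0$, for each $i\geq1$. Last come $a-\tau_i$ copies of $h_i$ and $\tau_i$ copies of $h_0$, for each $i\geq1$. The remaining vectors do not depend on $\tau$, and they go in the middle in a fixed order.

Let $\psi_\tau(0)=0$, and let the derivative of $\psi_\tau$ on $[j-1,j]$ be the $j$th vector minus $h$. Then (1) holds. Since $\nu a\leq R/6$, on $[R/6,5R/6]$ we have
$$\psi_\tau-\psi_{\tau'}=\sum_i(\tau_i-\tau_i')(h_i-h_0).$$
Keep only those $\tau$ whose coordinates are multiples of $\lceil100/\rho\rceil$. For large $R$ there are at least $cR^\nu$ of them, and \eqref{eq:indep} gives (2).
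\end{proof}

We use the following form of the Lov\'asz local lemma \cite[Chapter 5]{AS}. Consider finitely many events, each determined by some of a family of independent variables. Suppose that each has probability at most $1/K$ and shares variables with at most $\Delta$ others. If $K\geq3(\Delta+1)$, then with positive probability none of them occurs.

\begin{proposition}\label{prop:sufficient}
If $B$ has the infinite tree property and $Y$ is a doubling metric space with a Lipschitz light map $u\colon Y\to\R$, then $Y$ admits a bi-Lipschitz embedding into $B$.
\end{proposition}

\begin{proof}
We may assume that $u$ is $1$-Lipschitz and that $u(o)=0$ for some $o\in Y$. Let $C$ be the lightness constant of $u$, and let $C_0,\alpha$ be the doubling constants. Apply Lemma \ref{lem:moves} with $\nu>4\alpha$, taking $R$ so large that
\begin{equation}\label{eq:K}
K\geq3(\Delta+1),\qquad\text{where}\quad \Delta=C_0^2(9CR^2)^{2\alpha}.
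\end{equation}
Put $r_k=R^{-k}$ for $k\in\Z$.

\smallskip
\textit{Step 1: the construction.} Fix $\theta\in\{\frac13,\frac23\}$. Since $R\equiv1\pmod 3$, the grids $\mathcal G_k=r_k(\Z+\theta)$ increase with $k$. A \textit{cell of generation $k$} is an $r_k$-component of $u^{-1}(I)$, where $I=[a,a+r_k)$ and $a\in\mathcal G_k$. We say that the cell lies over $I$. The cells of generation $k$ partition $Y$ and have diameter at most $Cr_k$. Each is contained in a unique cell of generation $k-1$, its parent.

Call a cell \textit{central} if it contains $o$. Since $\dist(0,\mathcal G_k)=r_k/3$, each point lies in the central cell for all sufficiently negative $k$. Give each non-central cell $P$ a \textit{label} $\omega(P)\in\{1,\dots,K\}$, arbitrary for now.

We assign to every cell $P$, of generation $k$ over $I=[a,a+r_k)$, a slope $h(P)\in H$ and a profile $\Psi_P\colon\overline I\to B$. Fix $h_*\in H$. If $P$ is central, let $h(P)=h_*$ and $\Psi_P=0$. Otherwise, let $P'$ be its parent, and define recursively
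$$ h(P)=h(P')+\Psi_{P'}'|_I,\qquad \Psi_P(t)=r_{k+1}\,\psi_{h(P),\omega(P)}\Big(\frac{t-a}{r_{k+1}}\Big). $$
By Lemma \ref{lem:moves}(1), $\Psi_{P'}'$ is constant on $I$ and $h(P)\in H$. Let $g_k^\theta=\Psi_P\circ u$ on each cell $P$ of generation $k$. Profiles are $2$-Lipschitz and vanish at the ends of their intervals, so $\|g_k^\theta\|\leq r_k$.

Do this for both values of $\theta$, with separate labels, and set
$$ F_k=\sum_{j\leq k}\big(g_j^{1/3}+g_j^{2/3}\big),\qquad F=\lim_{k\to\infty}F_k. $$
The sum defining $F_k$ is finite at each point, and
\begin{equation}\label{eq:tail}
\|F-F_k\|\leq4r_{k+1}.
\end{equation}

\smallskip
\textit{Step 2: for any labels, $F$ is $16$-Lipschitz.} Fix $\theta$ and drop it from the notation. Let $P$ be a cell of generation $k$ over $I$, and let $-\infty\leq i\leq k$. On $P$, the sum $\sum_{i\leq j\leq k}g_j$ is a function of $u$, namely the sum of the profiles of $P$ and of its ancestors in these generations. The derivatives telescope to an element of $H-H$. Hence this function is $2$-Lipschitz on $\overline I$.

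Let $p\neq p'$ with $u(p)\leq u(p')$, and choose $k$ with $r_{k+1}<d(p,p')\leq r_k$. The terms with $j>k$ contribute at most $4d(p,p')$ to the difference between $p$ and $p'$. If $(u(p),u(p')]$ misses $\mathcal G_k$, then $p$ and $p'$ share a cell of generation $k$, and the other terms contribute at most $2d(p,p')$.

Otherwise this interval contains exactly one $a\in\mathcal G_k$. Let $i$ be least with $a\in\mathcal G_i$. Then $p$ and $p'$ share a cell of generation $i-1$, so the terms with $j<i$ contribute at most $2d(p,p')$. For $i\leq j\leq k$, the profiles of the cells containing $p$ or $p'$ all vanish at $a$. So these terms contribute at most
$$2(a-u(p))+2(u(p')-a)\leq2d(p,p').$$
Thus each value of $\theta$ gives an $8$-Lipschitz map.

\smallskip
\textit{Step 3: the choice of labels.} Let $Z_k$ be a maximal $r_{k+1}$-separated subset of $Y$. We claim that the labels can be chosen so that, for all $k$,
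\begin{equation}\label{eq:sep}
\|F_k(z)-F_k(z')\|\geq50r_{k+1}\quad\text{if } z,z'\in Z_k \text{ and } 2Cr_k<d(z,z')\leq4Cr_{k-1}.
\end{equation}
Each of these conditions involves finitely many labels, all of generation at most $k$. By compactness, it suffices to satisfy any finite set of them. We do so one generation at a time. Fix the labels of generation less than $k$, which fixes the slopes of generation $k$. Choose the labels of generation $k$ independently and uniformly.

Consider a pair $z,z'$ as in \eqref{eq:sep}. One of the two points, say $z$, is farther than $Cr_k$ from $o$. For one value of $\theta$, we have $\dist(u(z),\mathcal G_k)\geq r_k/6$. Let $P$ be the cell of generation $k$ containing $z$ for this $\theta$. It contains neither $o$ nor $z'$. Condition on all the other labels. By Lemma \ref{lem:moves}(2), the $K$ choices of $\omega(P)$ give $100r_{k+1}$-separated values of $F_k(z)-F_k(z')$. So \eqref{eq:sep} fails for this pair with probability at most $1/K$.

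This event depends only on the labels of the cells containing $z$ or $z'$. If another pair involves one of these cells, both of its points lie within $9Cr_{k-1}=9CR^2r_{k+1}$ of $z$. There are at most $\Delta$ such pairs. By \eqref{eq:K}, the local lemma proves the claim.

\smallskip
\textit{Step 4: the lower bound.} Given $p\neq p'$, choose $k$ with $3Cr_k<d(p,p')\leq3Cr_{k-1}$. Take $z,z'\in Z_k$ within $r_{k+1}$ of $p,p'$. Then \eqref{eq:sep} applies to $z,z'$. Together with \eqref{eq:tail} and Step 2, it gives
$$ \|F(p)-F(p')\|\geq(50-8-32)r_{k+1}\geq\frac{10}{3CR^2}\,d(p,p'). \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:necessary} shows that (1) implies (2), and Proposition \ref{prop:sufficient} shows that (2) implies (3). Since $\M$ is doubling, Lemma \ref{lem:light} shows that (3) implies (1).
\end{proof}

\section{Proof of Theorem \ref{thm:quant}}

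In this section $D=2$, $n\geq2$ is finite, and ``slit'' means a slit of level less than $n$. We start with the lower bound, which for Euclidean targets is due to \cite{EBJ}.

\begin{lemma}\label{lem:lower}
If the norm of $B$ satisfies \eqref{eq:convex}, then $c_B(\M_n)\gtrsim(n/\log n)^{1/q}$, with a constant depending on $q$ and $\kappa$.
\end{lemma}

\begin{proof}
Let $f$ satisfy \eqref{eq:bilip}. For an interval $I=[y,y']$, put
$$\sigma(x,I)=\frac{f(x,y')-f(x,y)}{y'-y}.$$
Let $V_k\leq L$ be the supremum of $\|\sigma(x,I)\|$ over non-dyadic $x$ and dyadic intervals $I$ of length $2^{-k}$. The same bound holds for the one-sided limits $\sigma(x_0^\pm,I)$. Let $N\geq1$ be least with $8qL^q2^{-N}\leq\kappa/4$. Suppose that $k+N<n$, and write $V=V_{k+N+2}$.

Take $x$ and $I$ as in the definition of $V_k$. Let $x_0$ be the midpoint of the dyadic interval of length $2^{-k-N}$ containing $x$. By Lemma \ref{lem:basic}(1),
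\begin{equation}\label{eq:shift}
\|\sigma(x,I)-\sigma(x_0^+,I)\|\leq8L2^{-N}.
\end{equation}
Half of $\{x_0\}\times I$ consists of slits $\{x_0\}\times J$ of level $k+N$. The rest consists of dyadic intervals of length $2^{-k-N-2}$.

For such a slit, let $a=\sigma(x_0^+,J)=\sigma(x_0^-,J)$. On the right side, the values of $\sigma$ on the two halves of $J$ are $a+b_+$ and $a-b_+$. On the left they are $a+b_-$ and $a-b_-$. By Lemma \ref{lem:basic}(2), $\|b_+-b_-\|\geq2$, so one of $b_\pm$ has norm at least $1$. Now \eqref{eq:convex} gives $\|a\|^q\leq V^q-\kappa$.

By convexity, $\|\sigma(x_0^+,I)\|^q\leq V^q-\kappa/2$. With \eqref{eq:shift} and the choice of $N$, this yields
$$V_k^q\leq V_{k+N+2}^q-\kappa/4.$$
Iterating, $L^q\geq\frac\kappa4\lfloor n/(N+2)\rfloor$. Thus $n\lesssim L^q\log(2L)$, and the lemma follows.
\end{proof}

For the upper bound, fix an integer $N\geq1$. For a slit $s$, define
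$$ \varphi_s(x,y)=\begin{cases}\max\{0,\ \delta_s(y)-2^N(x-x_s)\}, & x>x_s,\\ 0, & x\leq x_s.\end{cases} $$
This function is continuous off $s$, and jumps by $\delta_s(y)$ across $s$. It is positive on a thin open triangle $T_s$ with base $s$. Let $T_s^+$ and $T_s^-$ be the open lower and upper halves of $T_s$. On $T_s^\pm$ we have $\nabla\varphi_s=(-2^N,\pm1)$.

\begin{lemma}\label{lem:nested}
Let $s\neq s'$ be slits of levels $k\leq k'$, and suppose that $T_s$ meets $T_{s'}$. Then $k'\geq k+N+2$, and $T_{s'}$ lies in $T_s^+$ or in $T_s^-$. Moreover, the vertical distance from $T_{s'}$ to the non-vertical sides of $T_s^\pm$ is at least $2^{-k'-2}$.
\end{lemma}

\begin{proof}
Triangles of the same level are disjoint, so $k'>k$. Then $x_{s'}-x_s$ is an odd multiple of $2^{-k'-1}$. The widths of the two triangles are $2^{-k-2-N}$ and $2^{-k'-2-N}$. For them to meet, we need
$$2^{-k'-1}\leq x_{s'}-x_s<2^{-k-2-N}.$$
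Hence $k'\geq k+N+2$, and $T_{s'}$ lies to the right of $s$.

On each non-vertical side of $T_s^\pm$, one of the three functions $y$, $y+2^Nx$, $y-2^Nx$ is constant, with value in $2^{-k-2}\Z\subseteq2^{-k'}\Z$. At $(x_{s'},y_{s'})$, all three are odd multiples of $2^{-k'-1}$, because $N\geq1$. On $T_{s'}$ they differ from these values by less than $2^{-k'-2}$. This proves the remaining claims.
\end{proof}

Thus a point lies in only about $n/N$ triangles. The price is a horizontal derivative of size $2^N$ on each of them. We keep these derivatives from accumulating by using each increment of a tree twice, with opposite signs.

\begin{proposition}\label{prop:upper}
Let $m=\lceil n/N\rceil$.
\begin{enumerate}
\item If $B$ contains a $1$-tree of depth $m$ with $\|b_t\|\leq T$ and $\|w_t\|\leq\beta$ for all $t$, then $c_{\R^2\oplus B}(\M_n)\lesssim2^N\beta+T$.
\item $c_{\R^3}(\M_n)\lesssim2^N+\sqrt m$.
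\end{enumerate}
The constants are absolute.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:nested}, the triangles containing $T_s$ form a chain $T_{s_1}\supset\dots\supset T_{s_i}=T_s$ with $i\leq m$. Call $i$ the \textit{rank} of $s$, and define signs $\epsilon_j$ by $T_{s_{j+1}}\subseteq T_{s_j}^{\epsilon_j}$.

We assign a word $t(s)$ to each slit of odd rank $i$. If $i=1$, it is the empty word. If $i\geq3$, then $t(s)=t(s_{i-2})$ when $\epsilon_{i-2}=\epsilon_{i-1}$, and otherwise $t(s)$ is $t(s_{i-2})$ followed by $\epsilon_{i-2}$. Put $v_s=\frac12w_{t(s)}$ if $i$ is odd, and $v_s=-v_{s_{i-1}}$ if $i$ is even. Define
$$ F(x,y)=y\,b_\emptyset+\sum_s\varphi_s(x,y)\,v_s. $$

Along a chain, the slits of ranks $2j-1$ and $2j$ together contribute $0$ to $\partial_xF$. They contribute $\frac12(\epsilon_{2j-1}-\epsilon_{2j})w_t$ to $\partial_yF$, where $t=t(s_{2j-1})$. By induction, at almost every point there is a word $t$ with
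\begin{equation}\label{eq:grad}
\partial_xF\in\{0,-2^{N-1}w_t\},\qquad \partial_yF\in\{b_t,\ b_t\pm\tfrac12w_t\}.
\end{equation}
Off the slits, $F$ is continuous and piecewise affine. So it is $L$-Lipschitz on $\M_n$, with $L=2^N\beta+T$.

We now reduce the lower bound to special pairs. Let $p=(x,y)$ and $p'=(x',y')$ lie in $A$, with $r=x'-x>0$. Such pairs suffice, by symmetry and density. Choose $j$ with $2^{-j-1}\leq r<2^{-j}$. If $(x,x')$ contains a point of $2^{-j}\Z$, call it $x_0$. Otherwise let $x_0$ be the midpoint of the dyadic interval of length $2^{-j}$ containing $x$ and $x'$. By Lemma \ref{lem:basic}(1), $p$ and $p'$ are within $8r$ of
$$ z=(x_0^-,y)\quad\text{and}\quad z'=(x_0^+,y'), $$
respectively. Suppose that $G$ is an $O(L)$-Lipschitz map with $\|G(z)-G(z')\|\gtrsim d(z,z')$ for all pairs of this form. Then
$$d(p,p')\lesssim\|G(p)-G(p')\|+Lr,$$
so the map $(Lx,G)$ has distortion $\lesssim L$.

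For such a pair, let $\delta=\delta_s(y')$ if $(x_0,y')$ lies in a slit $s$. Otherwise let $\delta=0$ and omit the term $\delta v_s$ below. Then
\begin{equation}\label{eq:pair}
d(z,z')\leq|y-y'|+2\delta,\qquad F(z')-F(z)=\big(F(x_0^-,y')-F(x_0^-,y)\big)+\delta v_s.
\end{equation}
In particular, $\|F(z')-F(z)\|\geq\delta/2-L|y-y'|$. So we may take $G=(Ly,F)$, which proves (1).

For (2), use the tree in the Euclidean plane with $b_\emptyset=(10,0)$ in which $w_t$ is a unit vector orthogonal to $b_t$. Then $10\leq|b_t|\leq\sqrt{100+m}$ and $\beta=1$. We show that one may take $G=F$.

First we claim that, for non-dyadic $x$,
\begin{equation}\label{eq:vertical}
|F(x,y)-F(x,y')|\geq7|y-y'|.
\end{equation}
Let $J$ be the segment joining the two points. The triangles that contain $J$ in one of their halves form an initial part of a chain. Together with $yb_\emptyset$, they contribute a constant derivative of the form in \eqref{eq:grad}, which has norm at least $10$.

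Any other triangle contributes only if it contains an endpoint of $J$. For each endpoint, these triangles form a chain, and $J$ meets a non-vertical side of a half of the largest one. The function $\varphi_s$ of the largest changes by at most $|J|$ along $J$. By Lemma \ref{lem:nested}, the others have $\sup\varphi_s=2^{-k-2}\leq|J|$, where $k$ is the level of $s$. Their levels are distinct, so these suprema sum to at most $2|J|$. As $|v_s|=\frac12$, the two endpoints contribute at most $3|J|$ in total. This proves \eqref{eq:vertical}, which passes to one-sided limits.

If $|y-y'|\geq\delta$, then \eqref{eq:pair} and \eqref{eq:vertical} give $|F(z')-F(z)|\geq6|y-y'|\geq d(z,z')$.

If $|y-y'|<\delta$, then $(x_0,y)$ also lies in $s$. The only functions $\varphi_{s'}$ that are non-zero along the left side of $s$ are those with $T_{s'}\supsetneq T_s$. So $\partial_yF$ is constant there. It equals $b_t$ or $b_t\pm\frac12w_t$, where $t$ is the word for which $v_s=\pm\frac12w_t$. By \eqref{eq:pair}, the component of $F(z')-F(z)$ along $b_t$ has size at least $10|y-y'|$. Its component along $w_t$ has size at least $\frac12(\delta-|y-y'|)$. Hence
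$$|F(z')-F(z)|\geq\delta/3\geq d(z,z')/9. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Lemma \ref{lem:lower} gives the lower bounds. With Pisier's renorming, it also shows that $c_B(\M_n)\to\infty$ if $B$ is superreflexive.

For the upper bounds, let $q=2$ in the case of $\R^3$ and $q=\max\{2,p\}$ in the case of $L^p$. Take $N=\lceil(\log_2n)/(2q)\rceil$. Then $m\approx n/\log n$ and $2^N\leq2n^{1/(2q)}\lesssim m^{1/q}$. Proposition \ref{prop:upper}(2) handles $\R^3$, and hence $L^p$ for $p\leq2$. For $p>2$, apply Proposition \ref{prop:upper}(1) to the tree $b_t=\sum_it_ie_i$ in $\ell_p^m$, which has $\beta=1$ and $T=m^{1/p}$.

Finally, if $B$ is not superreflexive, write $B=E\oplus B'$ with $\dim E=2$. Then $B'$ is not superreflexive, so it contains uniformly bounded $1$-trees of every finite depth. Apply Proposition \ref{prop:upper}(1) with $N=1$.
\end{proof}

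\begin{remark}\label{rem:plane}
In the plane, $c_{\R^2}(\M_n)\gtrsim\sqrt n$. Indeed, let $f\colon\M_n\to\R^2$ satisfy \eqref{eq:bilip}. Each slit $s$ gives a circle $\pi^{-1}(s)$ with connected complement, so its image bounds a component of $\R^2\setminus f(\M_n)$. These components are distinct, and at most one is unbounded. If $s$ has level $k$, the circle consists of four arcs, with opposite arcs at distance at least $2^{-k-2}$. By Besicovitch's inequality \cite[Section 5.6]{BBI}, the corresponding component, if bounded, has area at least $4^{-k-2}$. The bounded components therefore have total area at least $(n-1)/16$, and they lie in a disk of radius $4L$.
\end{remark}

\section{Proof of Theorem \ref{thm:sponge}}

Now $D=3$. We will blow up an embedding at a well-chosen sequence of slits, obtaining one map for each side. Let
$$\Omega=\Q^2\cap(-\tfrac12,\tfrac12)^2,\qquad \Sigma=[-\tfrac14,\tfrac14]^2.$$
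A \textit{collinear triple} is a triple $\tau=(a,b,c)$ in $\Omega$ with $b\in[a,c]$. The \textit{defect} of a map $g$ from $\Omega$ to a Banach space is
$$ \Delta_\tau(g)=\|g(a)-g(b)\|+\|g(b)-g(c)\|-\|g(a)-g(c)\|\geq0. $$

\begin{lemma}\label{lem:blowup}
Suppose that $f\colon\Sp\to L^1(\mu)$ satisfies \eqref{eq:bilip}. Then there are a measure $\mu'$ and $L$-Lipschitz maps $g^+,g^-\colon\Omega\to L^1(\mu')$ such that
\begin{enumerate}
\item $\Delta_\tau(g^\pm)=0$ for every collinear triple $\tau$;
\item $g^+=g^-$ on $\Omega\setminus\Sigma$;
\item $\|g^+(a)-g^-(a)\|\geq\frac14$ whenever $|a|_\infty\leq\frac18$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a slit $s$ of level $k$, let
$$g_s^\pm(a)=2^kf(x_s^\pm,\ y_s+2^{-k}a).$$
By Lemma \ref{lem:basic}, these maps are $L$-Lipschitz and satisfy (2) and (3).

Fix $\tau$. For $(x,y)\in A$, let $E_k(x,y)$ be the defect on $\tau$ of $a\mapsto2^kf(x,y+2^{-k}a)$. Set $E_k(x,y)=0$ if this is undefined. For non-dyadic $x$, the map $f(x,\cdot)$ is Lipschitz on $[0,1]^2$. By Kirchheim's theorem \cite{Ki}, for almost every $y$ there is a seminorm $\|\cdot\|_y$ with
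$$ \|f(x,y')-f(x,y'')\|=\|y'-y''\|_y+o(|y'-y|+|y''-y|). $$
Hence $E_k\to0$ almost everywhere. The $E_k$ are uniformly bounded, so $\int E_k\to0$.

Let $j$ be large. For each slit $s$ of level $k$ and each sign, take a dyadic cube of level $k+j$ on that side of $s$, with $(x_s,y_s)$ as a vertex. By Lemma \ref{lem:basic}(1), $|E_k-\Delta_\tau(g_s^\pm)|\leq36L2^{-j}$ at the points of $A$ in this cube. Averaging over the $8^k$ slits of level $k$ gives
$$ 8^{-k}\sum_s\Delta_\tau(g_s^\pm)\leq36L2^{-j}+8^j\int E_k. $$
Letting $k\to\infty$ and then $j\to\infty$, we see that the left side tends to $0$.

There are countably many triples. So there is a sequence of slits $s_i$ with $\Delta_\tau(g_{s_i}^\pm)\to0$ for every $\tau$ and both signs. Subtract $g_{s_i}^+(0)$ from both $g_{s_i}^+$ and $g_{s_i}^-$, and pass to the limit in an ultrapower of $L^1(\mu)$. This ultrapower is isometric to a space $L^1(\mu')$; see \cite{Hei}.
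\end{proof}

\begin{lemma}\label{lem:halfplane}
Let $E^+,E^-\subseteq\Omega$ agree outside $\Sigma$. Suppose that each of the four sets $E^\pm$ and $\Omega\setminus E^\pm$ contains $b$ whenever $(a,b,c)$ is a collinear triple and the set contains $a$ and $c$. Then each of the four sets contains all rational points of its convex hull, and the symmetric difference $E^+\triangle E^-$ lies in a line.
\end{lemma}

\begin{proof}
A rational point in the convex hull of a set of rational points is a rational convex combination of them. The first claim follows by induction on the number of terms.

Two polygons with rational vertices that meet have a common rational point. So the convex hulls of $E^+$ and $\Omega\setminus E^+$ are disjoint. If both sets are non-empty, they are weakly separated by a line meeting the open square $(-\frac12,\frac12)^2$. The same holds for $E^-$.

Any such line contains a segment in $(-\frac12,\frac12)^2\setminus\Sigma$, where $E^+$ and $E^-$ agree. Therefore, if one of $E^\pm$ is neither empty nor all of $\Omega$, then so is the other, with the same line and the same side. In the remaining case $E^+=E^-$.
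\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sponge}]
Section \ref{sec:notation} shows that $\Sp$ is Ahlfors $3$-regular, that $\pi$ is regular, and that the Lipschitz dimension is at most two. Proposition \ref{prop:necessary} excludes targets without the infinite tree property. It remains to exclude $L^1(\mu)$. The Lipschitz dimension is then exactly two, since spaces of Lipschitz dimension at most one embed into an $L^1$ space \cite{CK}.

Suppose there is an embedding, and let $g^\pm$ be as in Lemma \ref{lem:blowup}. Choose $m>18L$ points $a_1,\dots,a_m\in\Omega\cap[-\frac18,\frac18]^2$, no three on a line. Let $c_1,\dots,c_4$ be the corners of $[-\frac38,\frac38]^2$, in cyclic order.

Zero defect in $L^1(\mu')$ means that $g^\pm(b)$ lies between $g^\pm(a)$ and $g^\pm(c)$ almost everywhere. Since $\Omega$ is countable, for $\mu'$-almost every $\xi$ and all $t\in\R$ the sets
$$ E_t^\pm=\{a\in\Omega:g^\pm(a)(\xi)>t\} $$
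satisfy the hypotheses of Lemma \ref{lem:halfplane}. So $E_t^+\triangle E_t^-$ contains at most two of the $a_i$. If $E_t^+$ contains all of the $c_j$ or none of them, then so does $E_t^-$, and by convexity the symmetric difference contains no $a_i$. Integrating in $t$, we obtain
$$ \sum_{i=1}^m|g^+(a_i)-g^-(a_i)|\leq2\Big(\max_jg^+(c_j)-\min_jg^+(c_j)\Big)\leq2\sum_{j=1}^3|g^+(c_{j+1})-g^+(c_j)| $$
almost everywhere. Integrating in $\xi$ and using Lemma \ref{lem:blowup}(3) gives $m/4\leq9L/2$. This contradicts the choice of $m$.
\end{proof}

\end{document}
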